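# The cop number is sublinear in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $g$, every connected graph of Euler genus at most $g$ has cop number at most $g^{1-1/(100(\log\log g)^2)}$. All previous bounds were linear in $g$. This settles the question whether the cop number is sublinear in the genus, and proves Schröder's conjecture for all sufficiently large genus.

## 1. Introduction

In the game of cops and robber, the cops and then the robber choose vertices of a graph. The two sides then move alternately, each piece moving along an edge or staying put. The *cop number* $c(G)$ is the least number of cops who can force a capture. Graphs are finite and simple, and logarithms are to base 2.

**Previous results.** Aigner and Fromme [1] proved that $c(G)\le3$ for connected planar graphs. For connected graphs of orientable genus $g$, the successive upper bounds were:

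- $2g+3$, by Quilliot [19];
- $\lfloor 3g/2\rfloor+3$, by Schröder [20];
- $(4g+10)/3$, by Bowler, Erde, Lehner and Pitz [5];
- $(3-\sqrt3+o(1))g\approx1.268g$, announced by Erde and Lehner [10].

The known bounds for non-orientable surfaces are also linear [6]. Schröder conjectured that $c(G)\le g+3$, which was known for $g\le3$ [5, 13]. Mohar [17] found graphs with cop number $g^{1/2-o(1)}$ and conjectured that the exponent $1/2$ is correct; see [3].

It remained open whether the cop number is $o(g)$; see [5, 13] and the 2026 accounts [4, 14]. Erde [9] recently proved the bound $O(n^{3/4}\log n)$ for $n$-vertex graphs. This gives no bound in terms of the genus, since $n$ can be arbitrarily large.

**New result.** Write $\operatorname{eg}(G)$ for the Euler genus of $G$, which is at most twice the orientable genus.

> **Theorem.** For all sufficiently large $g$, every connected graph $G$ with $\operatorname{eg}(G)\le g$ satisfies
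> $$c(G)\le g^{\,1-\frac{1}{100(\log\log g)^2}}.$$

In particular, $c(G)=o(g)$ on both orientable and non-orientable surfaces, and Schröder's conjecture holds for all sufficiently large genus. The threshold is enormous, so small genus is not settled. We do not obtain $g^{1-\delta}$ for a fixed $\delta>0$.

**Method.** Our method loosely resembles an idea of Gavenčiak, Gordinowicz, Jelínek, Klavík and Kratochvíl [12] for string graphs. They add *deputies* to the cop guarding a shortest path, so that its neighbourhood is closed too, and they cut a surface along these thick walls. After cutting the surface along $O(g)$ shortest paths, we post cops, which we also call deputies, sparsely along the paths. The deputies then close whichever nearby paths the robber can reach.

Deputies are dispatched by the sampling and matching method of Lu and Peng [16], Scott and Sudakov [21], and Frieze, Krivelevich and Loh [11]; see also [4]. This works unless the robber stays where many paths pass close together. That region is covered by few balls, and we obstruct it recursively, using a thin band of small genus.

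## 2. Preliminaries

Let $B(Y,r)$ be the set of vertices within distance $r$ of $Y$. We call $Y$ an *$r$-net* of $H$ if $B(Y,r)=V(H)$. We use three known facts.

- **(F1)** A connected graph $H$ has a cellular embedding in a surface of Euler genus $\operatorname{eg}(H)$. Euler genus is invariant under subdivision, monotone under subgraphs and additive over components [18]. So the Euler genera of vertex-disjoint subgraphs of $H$ sum to at most $\operatorname{eg}(H)$.
- **(F2)** Subdividing every edge the same number of times does not decrease the cop number ([2]; [12, Lemma 7.1]).
- **(F3)** The maximum cop number $c^*(g)$ of connected graphs of Euler genus at most $g$ is finite [6, 19].

Throughout, $g$ is sufficiently large, and
$$\ell=\lceil\log g\rceil,\qquad L=4\ell,\qquad p=\lceil\log\ell\rceil,\qquad J=4p^2,\qquad \varepsilon=\frac1{4(J+1)}.$$

At time $t$ the robber is at $x_t$. The cops move, and then he moves to $x_{t+1}$. He is *caught at time $t$* if a cop is on $x_t$ or moves onto it. A set is *guarded from time $t$* if he is caught whenever he is in it at time $t$ or later.

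**Lemma 1** (Aigner–Fromme [1], with timing). *Let $P$ be a shortest path starting at $v$, of length $|P|$. A cop who is at $v$ at time $t_0$ can guard $P$ from the first time $t$ with $\min\{d(v,x_t),|P|\}\le t-t_0$.*

*Proof.* Number the vertices of $P$ from $0$, and put $\sigma_t=\min\{d(v,x_t),|P|\}$. This changes by at most one per round, and it is the number of $x_t$ if $x_t\in P$. At time $t$ the cop steps towards $\sigma_t$, or stays if already there. Once a move ends at $\sigma_t$, all later moves do. Until then, by induction, the move at time $t$ ends at vertex $t-t_0+1<\sigma_t$. ∎

A *post* is a labelled object located at a vertex. Several posts may share a vertex. The next lemma is the method of [11, 16, 21].

**Lemma 2.** *Consider at most $M<2^L$ posts, a number $Q\ge1$ and a distance $d$. For a set $S$ of posts, let $N(S)$ be the set of posts within distance $d$ of $S$. One can place at most $32LM/Q$ cops so that every set $E$ of posts has a subset $S$ with these properties: $|N(S)|\le Q|E|$, and the posts of $E\setminus S$ can be assigned distinct cops within distance $d$.*

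*Proof.* If $16L/Q\ge1$, put a cop on every post. Otherwise put a cop on each post independently with probability $16L/Q$.

Let $T$ be a nonempty set of posts with $|N(T)|>Q|T|$. By Chernoff's bound, $N(T)$ receives fewer than $|T|$ cops with probability at most $e^{-2L|T|}$. These probabilities sum to at most $\sum_{t\ge1}(2^Le^{-2L})^t<1/2$. By Markov's inequality, some placement has at most $32LM/Q$ cops and no such failure.

Given $E$, take a maximal $S\subseteq E$ with $|N(S)|\le Q|S|$. Every nonempty $T\subseteq E\setminus S$ has $|N(T)|>Q|T|$, so Hall's theorem gives the assignment. ∎

We also need a standard ball-growing decomposition; compare [15].

**Lemma 3.** *Let $\Delta>0$ and let $X$ be a set of fewer than $2^L$ vertices. Then $X$ can be partitioned into at most $L$ classes, and each class into clusters of diameter at most $2(L-1)\Delta$, so that distinct clusters of one class are more than $\Delta$ apart.*

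*Proof.* Let $W$ be the set of unclassified points. Choose $y\in W$ and the least integer $i\ge0$ with
$$|W\cap B(y,(i+1)\Delta)|\le2|W\cap B(y,i\Delta)|.$$
Then $i\le L-1$. Make $W\cap B(y,i\Delta)$ a cluster, delete $B(y,(i+1)\Delta)$ from $W$, and repeat until $W$ is empty. These clusters form a class containing at least half of the unclassified points. After $L$ classes, no points remain. ∎

**Clocks.** Let $\tau\ge1$ be an integer. A *$\tau$-clock* has tick $0$ when it is started. Each later tick occurs as soon as the robber's positions since the previous tick, inclusive, form a set of diameter $\tau$. Thus between ticks $a$ and $b$:

- at least $(b-a)\tau$ rounds pass;
- the robber's positions form a set of diameter at most $(b-a)\tau$.

A clock may stop ticking, in which case the robber stays within distance $\tau$ of his position at the last tick.

## 3. Cells and fences

Let $Y\subseteq V(H)$ meet every component of $H$. Fix a breadth-first spanning forest $F$ with root set $Y$. The *root path* of a vertex is its path in $F$ to $Y$. It is a shortest path in $H$.

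The following lemma uses the tree–cotree construction [7, 8].

**Lemma 4.** *$V(H)$ can be partitioned into at most $24(\operatorname{eg}(H)+|Y|)$ cells, each with a fence consisting of at most six root paths, so that the following hold.*

*(a) If $uv$ is an edge with $u$ in a cell $C$ and $v\notin C$, then $u$ or $v$ lies on the fence of $C$.*

*(b) Each cell meets at most six trees of $F$.*

*(c) If $H$ is connected and the fence of the robber's cell is guarded, then six further cops can catch him.*

*Proof.* By (F1) we may assume that $H$ is connected. If it has at most two vertices, make each vertex a cell, fenced by its own root path.

Otherwise embed $H$ cellularly in a surface of Euler genus $h=\operatorname{eg}(H)$. Triangulate the faces by adding diagonals, allowing loops and parallel edges. Let $\Gamma$ be the dual graph with the edges dual to $F$ deleted. It has maximum degree at most three. It is connected, since a forest does not separate the surface. Euler's formula gives
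$$|E(\Gamma)|-|V(\Gamma)|+1=h+|Y|-1.$$

For a triangle $t$, let $\beta(t)$ be the union of the root paths of its corners. Put $\Gamma_v=\{t:v\in\beta(t)\}$. These are the triangles incident with the subtree of $F$ formed by $v$ and its descendants.

The boundary of a thin disc around that subtree visits exactly these triangles. It crosses $F$ at most once, on the edge from $v$ to its parent. Hence $\Gamma_v$ is nonempty and connected in $\Gamma$. Also, $\Gamma_u\cap\Gamma_v\ne\emptyset$ for every edge $uv$.

Fix a spanning tree $T$ of $\Gamma$. Let $S_0$ consist of the ends of all edges of $\Gamma$ outside $T$, together with one triangle at each root. Form $S$ by adding the branch vertices of the smallest subtree of $T$ containing $S_0$. Then
$$|S|\le2|S_0|\le6(h+|Y|).$$
There are at most $3|S|$ components of $\Gamma-S$, and each is a subtree of $T$. Each has at most two neighbours in $S$, since the median in $T$ of three neighbours would be a branch vertex inside the component.

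If $\Gamma_v$ meets $S$, assign $v$ to some $s\in S\cap\Gamma_v$. Otherwise assign $v$ to the component $D$ of $\Gamma-S$ containing $\Gamma_v$. This gives at most $4|S|$ cells. The cell of $s$ has fence $\beta(s)$. The fence of the cell of $D$ is the union of $\beta(s)$ over the neighbours $s$ of $D$.

A cell of the first kind lies on its own fence, so (a)–(c) hold for it. Consider the cell of a component $D$.

For (a), the connected set $\Gamma_v$ meets $D$ but is not contained in $D$. So it contains a neighbour of $D$, and $v$ is on the fence.

For (b), let $y$ be the root of a vertex of the cell. Then $\Gamma_y$ meets both $D$ and $S$, so $y$ is on the fence. A fence contains at most six roots.

For (c), the robber stays in the cell by (a). Guard $\beta(t)$ for some $t\in D$, using three cops. The sets $\Gamma_x$ of his later positions all lie in one component $D'$ of $D-t$. Guard $\beta(t')$ with three more cops, where $t'$ is the neighbour of $t$ in $D'$. The sets $\Gamma_x$ now lie in one component of $D'-t'$. This is also a component of $D-t'$, so the first three cops are free. Repeating this shrinks the component until he is caught. ∎

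Suppose that $Y$ is an $r$-net, with $r\ge1$. By (b), a walk inside one cell has diameter at most $12r+5\le17r$. So by (a):

> **(∗)** Once the fence of his cell is guarded, the robber cannot get further than $17r$ from his current position without being caught.

## 4. Two uses of deputies

Both lemmas in this section use the following setup. We are given at most $M<2^L$ posts, integers $\tau\ge1$ and $1\le u\le J$, and reals $Q\ge1$ and $k>0$. Put
$$T_j=2^j+3,\qquad d_j=(2^j+2)\tau.$$
For $0\le j<u$, place *platoon $j$* by Lemma 2 with distance $d_j$, and write $N_j$ for the corresponding neighbourhood. The platoons contain at most $32JLM/Q$ deputies in total.

Call a vertex *crowded* if more than $k$ posts lie within distance $5\tau$ of it. Let $X$ be a maximal set of crowded vertices at pairwise distance greater than $10\tau$. Then $|X|\le M/k$, and no vertex outside $B(X,10\tau)$ is crowded.

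### Closing a cell

**Lemma 5.** *Let $r=2^J\tau$. Suppose that either $Y$ is an $r$-net of $H$, or $H$ is connected and $|Y|=1$. Fix cells as in Lemma 4. Let $Q,k\ge1$, and let*
$$144\cdot2^J(\operatorname{eg}(H)+|Y|)\le M<2^L,\qquad W=12(7Q2^J)^J.$$
*There are a set $X\subseteq B(Y,r+5\tau)$ with $|X|\le M/k$, and a placement of at most $32JLM/Q+kW|Y|$ cops, with the following property.*

*Suppose a $\tau$-clock is started when the robber is outside $B(X,10\tau)$. If he stays in $B(Y,r)$ up to tick $T_J$, then he is caught or the fence of his cell is guarded from that tick on.*

*Proof.* For each cell, take the part of each fence path lying in $B(Y,r)$. Divide it into at most $2^J$ subpaths of length at most $\tau$. Call these the *pieces* of that cell. Regard each piece as a post, located at its first vertex and labelled by its cell. There are at most $M$ posts. Use the setup with $u=J$, and place $\lfloor kW\rfloor$ reserve cops at each root.

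Let the robber be at $x$ at tick $0$. Let $\mathcal A_0$ consist of his cell and all cells with a post within distance $5\tau$ of $x$. Then $|\mathcal A_0|\le k+1\le2k$.

Given $\mathcal A_j$ with $j<J$, let $E_j$ be the set of pieces of its cells. Choose $S_j\subseteq E_j$ by Lemma 2 for platoon $j$. Form $\mathcal A_{j+1}$ by adding to $\mathcal A_j$ the cells of the pieces in $N_j(S_j)$. Since $|E_j|\le6\cdot2^J|\mathcal A_j|$, we have
$$|\mathcal A_{j+1}|\le7Q2^J|\mathcal A_j|,\qquad\text{and hence}\qquad 6|\mathcal A_J|\le kW.$$

All these sets are known at tick $0$, and all cops set off at once. For each piece of $E_j\setminus S_j$, its assigned deputy walks to the post and applies Lemma 1. This takes at most $d_j+\tau=T_j\tau$ rounds, so the piece is guarded from tick $T_j$.

The reserves apply Lemma 1 to all the fence paths of cells in $\mathcal A_J$. At least $r$ rounds pass before tick $T_J$. Either these paths have length at most $r$, or the robber is within distance $r$ of their common root. So they are guarded, in their entirety, from tick $T_J$.

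It remains to show that an uncaught robber's cell at tick $T_j$ belongs to $\mathcal A_j$.

At tick $T_0=4$, he either is in his initial cell or has touched the fence of his current cell, by Lemma 4(a). In the latter case, that cell has a post within distance $5\tau$ of $x$. So the claim holds for $j=0$.

Suppose he is in $C\in\mathcal A_j$ at tick $T_j$, and in $C'\ne C$ at tick $T_{j+1}$. Between these ticks he touches a piece $e$ of $C$ and a piece $e'$ of $C'$. As he is not caught, $e\in S_j$. The two posts are at distance at most $\tau+2^j\tau+\tau=d_j$. Hence $e'\in N_j(S_j)$ and $C'\in\mathcal A_{j+1}$. ∎

### Replacing a defence by deputies

A *$\tau$-defence* of $Z\subseteq V(H)$ is a family of disjoint teams of cops with prescribed starting positions. Each $x\in Z$ is assigned a team, subject to two conditions.

- **(D1)** The team of $x$ starts within distance $\tau$ of $x$.
- **(D2)** Suppose the robber is at $x$ at tick $a$ of a $\tau$-clock, and the team of $x$ is in its starting position. The team can catch him if he stays in $Z$ up to tick $a+1$. In any case it can be back in its starting position by tick $a+2$.

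The *size* of the defence is its total number of cops. In the next lemma the defence is only a plan: its cops are not actually present.

**Lemma 6.** *Let $Y$ be a $2^u\tau$-net of $H$, where $1\le u\le J$. Suppose that $Z$ has a $\tau$-defence of size at most $M<2^L$. Let $Q\ge1$, $k>0$ and $W=Q^J$. There are a set $X$ with $|X|\le M/k$, and a placement of at most $32JLM/Q+kW|Y|$ cops, with the following property.*

*Suppose a $\tau$-clock is started when the robber is outside $B(X,10\tau)$. If he stays in $Z$ up to tick $T_u+1$, he is caught.*

*Proof.* Use the setup with one post at the starting position of each cop of the defence. Place $\lfloor kW\rfloor$ reserves at each vertex of $Y$.

Let $E_0$ be the set of posts within distance $5\tau$ of the robber at tick $0$. For $j<u$, choose $S_j\subseteq E_j$ by Lemma 2 and put $E_{j+1}=N_j(S_j)$. Then $|E_u|\le kQ^u\le kW$.

Setting off at tick $0$, platoon $j$ occupies $E_j\setminus S_j$ by tick $T_j$, and the reserves occupy $E_u$ by tick $T_u$.

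Suppose the robber stays in $Z$. Let $P_j$ be the set of posts of the team assigned to his position at tick $T_j$. If all of $P_j$ is occupied at that tick, the occupying cops play the team's strategy and catch him.

Suppose this never happens. By (D1), $P_0\subseteq E_0$. If $P_j\subseteq E_j$ and $j<u$, then $P_j$ contains a post $e\in S_j$. Every post of $P_{j+1}$ is within distance $\tau+2^j\tau+\tau=d_j$ of $e$, so $P_{j+1}\subseteq E_{j+1}$. Thus $P_u\subseteq E_u$. But $E_u$ is fully occupied at tick $T_u$, a contradiction. ∎

## 5. Barriers

A *$\rho$-barrier* for a possibly disconnected graph $H$ is a placement and strategy of cops in $H$ with the following property. Wherever the robber starts, he is caught no later than when he reaches distance $\rho$ from his starting vertex. Put
$$A=288\cdot2^{3J},\qquad f(i)=A\,2^{-\varepsilon i},\qquad r_i=2^{J(i+1)}.$$

**Proposition 7.** *Let $0\le i\le\ell$ and $r\ge r_i$ be integers. If $\operatorname{eg}(H)\le g$ and $Y$ is an $r$-net of $H$, then $H$ has an $\ell r$-barrier with at most*
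$$f(i)\bigl(\operatorname{eg}(H)+2^i|Y|\bigr)$$
*cops.*

The proof is by induction on $i$. We use the induction hypothesis through the following lemma.

**Lemma 8.** *Suppose Proposition 7 holds for $i$. Let $\operatorname{eg}(H)\le g$, let $X\subseteq V(H)$ with $|X|<2^L$, and let $\sigma\ge r_i$ and $\tau\ge8L\ell\sigma$ be integers. Then $Z=B(X,\sigma)$ has a $\tau$-defence of size at most*
$$Lf(i)\bigl(\operatorname{eg}(H[Z])+2^i|X|\bigr).$$

*Proof.* Put $\rho=\ell\sigma$, and apply Lemma 3 to $X$ with $\Delta=4\rho$. For each cluster $C$, let
$$X_C=X\cap B(C,\rho+2\sigma),\qquad U_C=B(X_C,\sigma)\subseteq Z\cap B(C,2\rho).$$
The set $U_C$ has diameter less than $8L\rho\le\tau$ in $H$, and $X_C$ is a $\sigma$-net of $H[U_C]$.

Let the team of $C$ be the $\rho$-barrier for $H[U_C]$ given by Proposition 7. Within one class the sets $U_C$ are disjoint, so (F1) gives the size bound.

For $x\in Z$, choose $y\in X$ within distance $\sigma$ of $x$. Assign to $x$ the team of the cluster $C$ containing $y$. Then $Z\cap B(x,\rho)\subseteq U_C$, which gives (D1).

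If the robber starts at $x$ and stays in $Z$ up to the next tick, he reaches distance $\rho$ from $x$, since $\tau\ge2\rho$. Up to the first such time he stays in $U_C$. Distances in $H[U_C]$ are at least those in $H$, so the barrier catches him. The team stays in $U_C$ while playing, so it can return in fewer than $\tau$ moves. This gives (D2). ∎

*Proof of Proposition 7.* Write $h=\operatorname{eg}(H)$ and $q=|Y|$. We may assume $q\ge1$. Our budget is
$$b=f(i)(h+2^iq).$$

**Base cases.** By Lemmas 1 and 4, $144(h+q)$ cops starting at the roots can guard all fences from time $r$. By (∗), they form an $\ell r$-barrier. This is within budget if $i\le12J(J+1)$, since then $f(i)\ge288$. It is also within budget if $q\ge h$.

So assume that $i>12J(J+1)$ and $q<h$, and that the proposition holds for smaller indices. Since $h+2^iq\le3g^2$ and $A=g^{o(1)}$, all numbers $M$ and all sizes $|X_j|$ below are less than $2^L$.

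**Parameters.** Put $r^*=2^J\lceil r/2^J\rceil$. Then $r\le r^*\le2r$, and $Y$ is an $r^*$-net. For $0\le j\le p$, define
$$u_j=p^2+3pj,\qquad \tau_j=r^*/2^{u_j}.$$
Then $u_p=J$, each $\tau_j$ is an integer at least $r_{i-1}$, and
$$\tau_j=2^{3p}\tau_{j+1}\ge8L\ell\cdot10\tau_{j+1}.$$

For $1\le j\le p$, define
$$\lambda_j=10p(J+1)+\lfloor i/2^{p-j+1}\rfloor.$$
Then $1\le\lambda_j\le i$. Since $i\le\ell\le2^p$, we also have $\varepsilon\lambda_1\le3p$.

We construct sets $X_p,\dots,X_1$, in that order, with
$$|X_j|\le2^{\lambda_j}q.\tag{1}$$
Put $Z_j=B(X_j,10\tau_j)$. By (1),
$$f(i-\lambda_j)\bigl(h+2^{i-\lambda_j}|X_j|\bigr)\le2^{\varepsilon\lambda_j}b.\tag{2}$$

The strategy has phases $0,1,\dots,p$, played in increasing order. Each phase has its own force of at most $b/\ell$ cops, who wait in position until it begins. Phase $j<p$ ends, and phase $j+1$ begins, as soon as the robber is outside $Z_{j+1}$.

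In each application of Lemma 5 or 6, we specify a number $a\ge0$ and take
$$M=2^ab,\qquad Q=2^{a+3p},\qquad k=\frac{b}{2\ell qW}.$$
The number of cops is then at most
$$32JL\,2^{-3p}b+\frac b{2\ell}\le\frac b\ell,$$
and the resulting set $X$ satisfies
$$|X|\le M/k=2^{a+1}\ell Wq\le QWq.\tag{3}$$

**Phase $p$.** Apply Lemma 5 with $\tau=\tau_p$ and $a=\varepsilon i+J$. Here $M=A2^J(h+2^iq)$ is large enough. Since $7Q2^J\le2^{\varepsilon i+3J}$,
$$QW\le(7Q2^J)^{J+1}\le2^{i/4+3J(J+1)}\le2^{i/2}.$$
In particular, $k\ge2^{i-\varepsilon i}/(QW)\ge1$, as Lemma 5 requires. Let $X_p$ be the resulting set. It satisfies (1), by (3).

This phase begins with the robber outside $Z_p$. Up to tick $T_J$ he moves distance at most $2r^*$. From then on the fence of his cell is guarded. By (∗), he cannot get further than $19r^*$ from where the phase began without being caught.

**Phase $j$, for $1\le j<p$.** Suppose $X_{j+1}$ has been constructed. Apply Lemma 8 with index $i-\lambda_{j+1}$. By (2), the set $Z_{j+1}$ has a $\tau_j$-defence of size at most
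$$L2^{\varepsilon\lambda_{j+1}}b\le2^ab,\qquad\text{where } a=\varepsilon\lambda_{j+1}+2p.$$
Apply Lemma 6 to this defence with $u=u_j$, and let $X_j$ be the resulting set. We have
$$\log(QW)=(J+1)(\varepsilon\lambda_{j+1}+5p)=\tfrac14\lambda_{j+1}+5p(J+1)\le\lambda_j.$$
So (3) gives (1).

This phase begins with the robber outside $Z_j$. By tick $2^{u_j}+4$ he is caught or the phase has ended. During the phase he therefore moves distance at most $2r^*$.

**Phase $0$.** Put $m=2^{7p}$ and $\sigma=10\tau_1\le\tau_0$. Apply Lemma 3 to $X_1$ with $\Delta=16m\tau_0$.

Fix one class, and let $\varphi$ be the distance to that class. For $1\le t\le m$, define
$$X^{t}=\{y\in X_1:|\varphi(y)-7t\tau_0|\le2\tau_0\},\qquad Z^{t}=B(X^{t},\sigma).$$
On the *band* $Z^t$ we have $|\varphi-7t\tau_0|\le3\tau_0$, so the $m$ bands are disjoint. By (F1), we can choose $t$ with
$$\operatorname{eg}(H[Z^t])+2^{i-\lambda_1}|X^t|\le\frac{h+2^{i-\lambda_1}|X_1|}{m}.$$
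By Lemma 8 and (2), this band has a $\tau_0$-defence of size at most $L2^{3p}b/m$.

Choose such a band for every class, and place two real copies of each defence. Start a $\tau_0$-clock when the game begins. One copy acts at even ticks and the other at odd ticks. By (D2), the robber is caught if he stays in a chosen band from one tick to the next. The number of cops is at most
$$2L^22^{3p}b/m\le b/\ell.$$

We claim that an uncaught robber moves distance at most $r^*$ in this phase. If he starts outside $Z_1$, the phase ends at once. Otherwise choose a class within distance $\sigma$ of his start, and let $\varphi$ and $t$ belong to that class.

Suppose that he reaches $\varphi\ge\Delta/2$ while staying in $Z_1$. Then part of his walk goes from $\varphi=(7t-1)\tau_0$ to $\varphi=(7t+1)\tau_0$ and stays between these values. This part lies in $Z^t$. Its ends are at distance at least $2\tau_0$, so it contains a whole interval between consecutive ticks. He is therefore caught.

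So $\varphi<\Delta/2$ while he stays in $Z_1$. Clusters of the class are more than $\Delta$ apart, so he stays within distance less than $\Delta/2$ of a single cluster. Including his last step, he moves distance at most
$$2L\Delta=128\ell m\tau_0\le2^{8p+7}\tau_0\le2^{p^2}\tau_0=r^*.$$

**Conclusion.** We use at most $(p+1)b/\ell\le b$ cops. An uncaught robber always stays within distance
$$r^*+2(p-1)r^*+19r^*\le(4p+36)r<\ell r$$
of his starting vertex. So the cops form an $\ell r$-barrier. ∎

## 6. Halving the genus

**Proposition 9.** *For all sufficiently large $g$,*
$$c^*(g)\le c^*(\lfloor g/2\rfloor)+g^{1-\varepsilon/3}.$$

*Proof.* It suffices to consider a connected graph $G$ with $g/2<\operatorname{eg}(G)\le g$. By (F1) and (F2), we may replace every edge by a path of length $2^{J(\ell+2)}$.

Choose a ball $B(o,s)$ inducing a subgraph of Euler genus greater than $g/2$, with $s$ as small as possible over all centres. Balls of radius less than $2^{J(\ell+2)}$ induce trees, so $s\ge2^{J(\ell+2)}$.

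**The hunters.** Every ball of radius $s-1$ induces a subgraph of Euler genus at most $g/2$. By (F1), the same bound holds for every component of $G-B(o,s)$.

A force of $c^*(\lfloor g/2\rfloor)$ *hunters* can catch the robber in any such subgraph or drive him out of it. They walk to their starting positions there and play a winning strategy.

The hunters alternately drive him into $B(o,s)$, and out of the ball of radius $s-1$ around his current position. If he is never caught, he therefore visits $B(o,s)$ infinitely often and travels distance $s$ infinitely often. In particular, no $\tau$-clock with $\tau\le s$ ever stops.

**A squad.** Put $\tau=\lceil10s/2^J\rceil$ and $R=2^J\tau$, so that $10s\le R\le11s$. Put $i=\lceil\ell/2\rceil$. A *squad* has two parts.

The first part is given by Lemma 5, with
$$H=G,\qquad Y=\{o\},\qquad M=144\cdot2^J(g+1),\qquad Q=2^{\varepsilon\ell},\qquad k=2^i.$$
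Let $X$ be the resulting set, and put $Z=B(X,10\tau)$. Since $W\le2^{\ell/4+O(J^2)}$, this part has at most
$$2^{O(J)}g^{1-\varepsilon}+g^{3/4+o(1)}$$
cops.

The second part is a $10\ell\tau$-barrier for $G[Z]$. Proposition 7 applies, since $X$ is a $10\tau$-net of $G[Z]$ and $10\tau\ge r_i$. As $2^i|X|\le M$, this part has at most
$$f(i)(g+M)\le2^{O(J)}g^{1-\varepsilon/2}$$
cops.

We use three squads and six spare cops. Since $J=o(\varepsilon\ell)$, their total number is at most $g^{1-\varepsilon/3}$.

**Raids.** A *raid* begins whenever the robber is in $B(o,4s)$ and no raid is in progress. It ends when he leaves $B(o,R)$. The squads handle successive raids in cyclic order.

During a raid, each cop of the active squad stays within distance $3R$ of the place where that cop started. Between the end of raid $n$ and the start of raid $n+3$, the robber passes five times between distances $4s$ and $R+1$ from $o$. This takes more than $5(R-4s)\ge3R$ rounds. So each squad has time to return before it is needed again.

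Suppose a raid begins with the robber at $x$. At some later time he reaches distance $10\ell\tau\le s/2$ from $x$, and up to that time the raid continues. The barrier catches him unless he is outside $Z$ at some moment in this period.

At the first such moment, the first part of the squad starts its clock. If the raid lasts through tick $2^J+3$, then by Lemma 5 he is caught or the fence of his cell is guarded. In the latter case the guards stay on the fence, and the six spare cops catch him by Lemma 4(c).

**Some raid lasts long enough.** Suppose the robber is never caught. An infinite raid would last through tick $2^J+3$, so all raids are finite. He visits $B(o,s)$ infinitely often, so some raid other than the first contains such a visit.

That raid begins at distance exactly $4s$ from $o$. So until the clock starts, he is at distance at least $3s$ from $o$. He then travels distance at least $2s$ to reach $B(o,s)$. After that he travels distance at least $R-s$ before leaving $B(o,R)$. The number of ticks during these two journeys is at least
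$$\frac{2s}{\tau}+\frac{R-s}{\tau}-2=2^J+\frac s\tau-2\ge2^J+3,$$
because $s/\tau\ge2^J/11$. So this raid lasts through tick $2^J+3$, a contradiction. ∎

*Proof of the Theorem.* Apply Proposition 9 to $g,\lfloor g/2\rfloor,\lfloor g/4\rfloor,\dots$, until the argument falls below the absolute threshold of that proposition. There are at most $\ell$ steps, and $\varepsilon$ does not decrease as $g$ decreases. By (F3), for large $g$,
$$c^*(g)\le O(1)+\ell\,g^{1-\varepsilon/3}\le g^{1-\varepsilon/4}.$$
Finally, for large $g$,
$$\frac\varepsilon4=\frac1{64p^2+16}\ge\frac1{100(\log\log g)^2}.\qquad∎$$
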